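\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cla}{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ci}{(\mathcal{C}_\infty)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Uniqueness of the split model]{Cone equivalences and uniqueness of the split model of a Lie group}
\author{Claude}
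\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cornulier showed that every connected Lie group is cone bilipschitz equivalent to a split solvable group of a special form, its model. We prove that the model is unique under a nondegeneracy condition, which allows exponential radicals of any nilpotency length and involves neither unimodularity nor curvature. For arbitrary connected Lie groups, we show that the brackets between independent weight spaces are invariants of cone bilipschitz equivalence.
\end{abstract}

\section{Introduction}

Let $X,Y$ be pointed metric spaces, and write $|\cdot|$ for the distance to the base point. A map $f:X\to Y$ is a {\it cone bilipschitz equivalence} if, for some $L\ge1$ and some sublinear function $q$, we have $d(y,f(X))\le q(|y|)$ for all $y$, and
$$L^{-1}d(x,x')-q(|x|+|x'|)\le d(f(x),f(x'))\le Ld(x,x')+q(|x|+|x'|)$$
for all $x,x'$. These maps were introduced by Cornulier \cite{Cor11}, and are now also called sublinear bilipschitz equivalences \cite{Cor19}. They induce bilipschitz homeomorphisms between asymptotic cones, and they include quasi-isometries.

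Let $\Ci$ be the class of semidirect products $G=R\rtimes H$ of simply connected nilpotent Lie groups such that
\begin{enumerate}
\item $H$ is a Carnot group;
\item $H$ acts $\R$-diagonalizably on the Lie algebra $\rr$ of $R$;
\item $R$ is the exponential radical, i.e.\ $G/R$ is the largest nilpotent quotient of $G$.
\end{enumerate}
By the main result of \cite{Cor11} (Theorem 1.2 and Corollary 1.3 there), every connected Lie group is cone bilipschitz equivalent to an explicit group in $\Ci$. Call any group of $\Ci$ in its equivalence class a {\it model} of it. The reduction becomes a classification exactly when the model is unique. Here is what is known in this direction.

\begin{itemize}
\item For nilpotent groups, uniqueness follows from Pansu's theorems \cite{Pan83,Pan89}.
\item Pallier distinguished the symmetric spaces of rank one \cite{Pal1}, and the diagonalizable Heintze groups with abelian nilradical \cite{Pal2}. He asks in \cite{Pal2} whether this extends to all Heintze groups.
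\item Grayevsky and Pallier \cite[Theorem~D]{GP} proved that two equivalent models are isomorphic when both are direct products of a Euclidean group, the Iwasawa subgroup $AN$ of a semisimple group, and Heintze groups with abelian nilradical.
\end{itemize}

So, in higher rank, the non-abelian radicals treated so far come from symmetric spaces. We recover the bracket of an arbitrary radical, apart from a part of rank one. To state this, write
$$\rr=\bigoplus_{\alpha\in\Hom(H,\R)}\rr_\alpha,\qquad \rr^*=\bigoplus_{\alpha\neq0}\rr_\alpha,$$
where $h\in H$ acts on $\rr_\alpha$ by $e^{\alpha(h)}$. Two weight vectors are {\it independent} if their weights are linearly independent. Let
\begin{itemize}
\item $\mm$ be the ideal generated by the brackets of independent weight vectors;
\item $\cc\subset\rr^*$ be spanned by the vectors of nonzero weight that commute with all weight vectors independent of them.
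\end{itemize}

\begin{defn}
A group in $\Ci$ is {\it nondegenerate} if
\begin{itemize}
\item[(N1)] $\cc\subset\mm$;
\item[(N2)] whenever $\alpha,\beta$ are linearly dependent weights of $\rr/\mm$ (possibly equal), $\alpha+\beta$ is neither zero nor a weight of $\cc$.
\end{itemize}
\end{defn}

Our main result is the converse of Cornulier's theorem for these groups. Nothing is assumed about the second group.

\begin{thm}\label{main}
Let $G$ be a connected Lie group with a nondegenerate model $G_\infty$. Then all models of $G$ are isomorphic to $G_\infty$. Thus a connected Lie group is cone bilipschitz equivalent to $G$ if and only if its model is isomorphic to $G_\infty$.
\end{thm}

\begin{cor}\label{crit}
This conclusion holds in each of the following cases.
\begin{itemize}
\item[(i)] $G$ has a model in which the center of $R$ lies in $[R,R]$, the distinct weights of $R/[R,R]$ are pairwise linearly independent, and none of their doubles is a weight of $R$.
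\item[(ii)] $G$ is semisimple with finite center, and its simple factors have real rank at least two. Then $G_\infty=AN$.
\end{itemize}
\end{cor}

Theorem \ref{main} comes from a statement valid for all connected Lie groups. A {\it ray} is a half-line $i=\R_{>0}\alpha$ in $\Hom(H,\R)$, with $\alpha\neq0$. Set
$$\nn_i=\bigoplus_{\alpha\in i}\rr_\alpha,\qquad \tr(i)=\sum_{\alpha\in i}(\dim\rr_\alpha)\,\alpha,$$
and say that $i$ is {\it occupied} if $\nn_i\neq0$. The group is {\it linked} if the identity is the only linear automorphism of the span of the weights that preserves each occupied ray and fixes each weight of $\mm$. By decomposing into eigenspaces, this holds as soon as $\mm\neq0$ and the nonzero weights cannot be split into two nonempty families whose spans meet trivially. Throughout, primes refer to the second group $G'$.

\begin{thm}\label{general}
Let $G,G'\in\Ci$ be cone bilipschitz equivalent. There are an isomorphism $H\to H'$, by which we identify these groups, and an $H$-equivariant linear map $\ell:\rr^*+\mm\to\rr'$ such that
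\begin{itemize}
\item[(a)] $[\ell x,\ell y]=\ell[x,y]$ whenever the weight vectors $x,y$ are independent or one of them is in $\mm$;
\item[(b)] $\ell$ induces a Lie algebra isomorphism $\mm\to\mm'$ and a linear isomorphism $\rr^*/\cc\to\rr'^*/\cc'$;
\item[(c)] if $G$ is linked, then $\tr(i)=\tr'(i)$ for every ray $i$.
\end{itemize}
\end{thm}

When all occupied rays are one-dimensional, (N1) can be dispensed with, so $R$ may have abelian direct factors.

\begin{cor}\label{generic}
Let $G,G'\in\Ci$ satisfy $\dim\nn_i\le1$ and $\dim\nn'_j\le 1$ for all rays. Suppose that $G$ is linked and that no two weights of $\rr/\mm$ add up to zero. If $G$ and $G'$ are cone bilipschitz equivalent, they are isomorphic.
\end{cor}

\begin{rem}
We do not prove that the model is always unique. When the weights span a line we have $\mm=0$ and $\cc=\rr^*$, and Theorem \ref{general} only gives $H\simeq H'$. In particular we do not answer Pallier's question on Heintze groups.
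\end{rem}

The proof first differentiates $f$ along random cosets of $H$. This idea goes back to the coarse differentiation of Eskin, Fisher and Whyte \cite{EFW} and of Peng \cite{Pe}. Rescaled height profiles on random cosets, and counts of separated points, are also used in \cite{OAI} for self-quasi-isometries of unimodular groups. We obtain an almost everywhere defined map $R\to R'$. Its distortion is only subexponential, so it cannot be differentiated again. Instead, commutation relations force it to be a homomorphism along $\mm$. This step uses a variant of Abels's amalgam of tame subgroups \cite{Ab}. Linearity then comes from the self-correction argument of \cite{BLR} and from stability of the Cauchy equation \cite{Hy}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Weights and brackets}

Let $G\in\Ci$. The subalgebra generated by $\rr^*$ is an ideal of the Lie algebra of $G$ with nilpotent quotient. Hence $\rr^*$ generates $\rr$. We write $\mm_\alpha=\mm\cap\rr_\alpha$, $\mm^*=\mm\cap\rr^*$ and $\mm_i=\mm\cap\nn_i$.

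\begin{lem}\label{ideal}
The space $\mm^*$ is spanned by the brackets of independent weight vectors. Moreover $\mm_0=\sum_{\alpha\neq0}[\rr_{-\alpha},\mm_\alpha]$ and $[\cc,\mm]=0$.
\end{lem}
\begin{proof}
For a line $L$ in $\Hom(H,\R)$, let $\jj_L$ be the sum of the $\rr_\beta$ and the $[\rr_\beta,\rr_\gamma]$, where $\beta,\gamma\notin L$. By the Jacobi identity it is an ideal. It contains all brackets of independent vectors, so it contains $\mm$. If $\alpha\neq0$ and $L=\R\alpha$, then $\jj_L\cap\rr_\alpha$ is spanned by brackets of independent vectors, and $\cc\cap\rr_\alpha$ commutes with $\jj_L$. This gives the first and last assertions. Since $\rr^*$ generates $\rr$, we have $\mm=\mm^*+[\rr^*,\mm]$, which gives the second.
\end{proof}

\begin{lem}\label{ndlinked}
A group satisfying \textnormal{(N1)} is linked.
\end{lem}
\begin{proof}
Let $T$ preserve the occupied rays and fix the weights of $\mm$. Let $\alpha$ be a nonzero weight which is not a weight of $\mm$. By (N1), $[\rr_\alpha,\rr_\beta]\neq0$ for some $\beta$ independent of $\alpha$. Then $T$ fixes $\alpha+\beta$ and has $\alpha$ and $\beta$ as eigenvectors, so $T\alpha=\alpha$.
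\end{proof}

\section{Illustration: some nondegenerate groups}

\begin{proof}[Proof of Corollary \ref{crit}, given Theorem \ref{main}]~
\begin{itemize}
\item[(i)] Choose weight vectors lifting a basis of $\rr/[\rr,\rr]$. Any two of them are independent or commute, so $\mm=[\rr,\rr]$, and (N2) follows. A weight vector in $\cc\smallsetminus\mm$ would commute with all these generators. It would then be central, hence in $\mm$. So (N1) holds.

\item[(ii)] The group $G$ is quasi-isometric to $AN\in\Ci$, whose weights are the positive restricted roots. Every nonzero $x\in\rr_\alpha$ belongs to an $\mathfrak{sl}_2$-triple with the coroot of $\alpha$. Hence $\ad x$ is injective on $\rr_\beta$ if $\langle\alpha,\beta\rangle<0$. It also maps $\rr_{\gamma-\alpha}$ onto $\rr_\gamma$ if $\langle\alpha,\gamma\rangle>0$ and $\gamma$ is independent of $\alpha$.

Each simple root has a neighbor in the Dynkin diagram, so no weight of $\cc$ is a multiple of a simple root. Any other positive root $\gamma$ pairs positively with some simple root, so $\rr_\gamma\subset\mm$. Both (N1) and (N2) follow.\qedhere
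\end{itemize}
\end{proof}

\begin{ex}
Case (i) covers the group of upper triangular $n\times n$ matrices with positive diagonal, for $n\ge3$. It also covers Abels's group of upper triangular $4\times4$ matrices with diagonal $(1,e^a,e^b,1)$, in which zero is a weight.
\end{ex}

\begin{ex}
Let $b:V_1\times V_2\to V_3$ be a bilinear map with trivial left and right kernels, whose image spans $V_3$. It defines a Lie algebra $V_1\oplus V_2\oplus V_3$, on which $\R^2$ acts with weights $\alpha,\beta,\alpha+\beta$, where $\alpha,\beta$ are the coordinates. By (i), the cone bilipschitz equivalence class of the resulting group determines $b$, up to linear changes of variables and exchange of $V_1$ and $V_2$. Taking $\dim V_k=4$, we get continuum many inequivalent groups with the same weights and multiplicities.
\end{ex}

\section{Cones and tangent maps}

\subsection{The cone of a model}\label{cone}

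Fix an ultrafilter $\omega$ on the positive reals that contains no bounded set. For a family $x=(x_t)$ of vectors, set
$$v(x)=\lim_\omega t^{-1}\log\|x_t\|.$$
The family is {\it moderate} if $v(x)<\infty$ and {\it negligible} if $v(x)=-\infty$. Moderate real families modulo negligible ones form an ordered field $K\supset\R$. Through exponential coordinates, we get a Lie algebra $\rr(K)$ and a group $R(K)$.

For $g\in R(K)$ with $\log g=\sum g_\alpha$, define its {\it depth} at $h\in H$ by
$$|g|_h=\max_\alpha\,\max\big(v(g_\alpha)-\alpha(h),0\big).$$
It is a Lipschitz function of $h$. By the Baker-Campbell-Hausdorff formula, there is a constant $C$, independent of $p$, such that
\begin{equation}\label{ultra}
|g_1\cdots g_p|_h\le C\max_q|g_q|_h.
\end{equation}
In particular the elements of depth zero at $h$ form a subgroup.

Endow $H$ with a Carnot-Carath\'eodory metric and its dilations $\delta_t$. The word length of $xh\in G$ is equivalent to $\log(1+\|\log x\|)+|h|$, up to additive and multiplicative constants \cite[Lemma~4.3 and proof of Theorem~4.4]{Cor11}. So every point of the asymptotic cone $X$ of $G$ is the class $[x,h]$ of a family $(x_t\delta_t(h))$, with $x\in R(K)$ and $h\in H$. Up to multiplicative constants,
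\begin{equation}\label{dist}
d([x,h],[xg,k])\simeq d(h,k)+|g|_h.
\end{equation}
We write $\pi[x,h]=h$, and call $h\mapsto[x,h]$ the {\it flat} of $x$. The next lemma says that a continuous lift of an almost affine map is almost a flat.

\begin{lem}\label{flat}
Let $G,G'\in\Ci$. Let $Q\subset H$ be compact and convex in exponential coordinates. Let $A(k)=h'D(k)$, where $h'\in H'$ and $D:H\to H'$ is a continuous homomorphism. Suppose that $\gamma:Q\to X'$ is continuous and $d(\pi\gamma,A)\le\eps$ on $Q$, with $\eps>0$. Then there is $y\in R'(K)$ such that $d(\gamma(k),[y,A(k)])\le C\eps$ on $Q$, where $C$ depends only on $G'$.
\end{lem}
\begin{proof}
Write $\gamma(k)=[y(k),\pi\gamma(k)]$. By (\ref{dist}), each $k$ has a neighborhood on which $|y(k)^{-1}y(k')|_{A(k)}\le C\eps$. We show that this local condition gives $y$ with $|y^{-1}y(k)|_{A(k)}\le C\eps$ for all $k$, with a larger $C$. The proof is by induction on $\dim R'$, for any nilpotent group with a diagonalizable action of $H'$.

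Let $Z$ be a central one-parameter subgroup, of weight $\beta$. Apply the induction hypothesis to $R'/Z$ and translate on the left. We may then assume that $y(k)=z(k)g(k)$, with $z(k)\in Z(K)\simeq K$ and $|g(k)|_{A(k)}\le C\eps$. By (\ref{ultra}), for $k'$ near $k$ we have
$$v(z(k)-z(k'))\le\beta(A(k))+C\eps.$$
Let $k_0$ minimize the affine function $\beta\circ A$ on $Q$. Subdivide the segment from $k_0$ to $k$. Since $v$ is ultrametric, we get $v(z(k)-z(k_0))\le\beta(A(k))+C\eps$. So $y=z(k_0)$ works.
\end{proof}

\subsection{Random flats}

An ultraproduct of probability spaces $(Y_t,\mu_t)$ carries the Loeb probability measure \cite{Lo}. It gives mass $\lim_\omega\mu_t(E_t)$ to each {\it internal} set, i.e.\ to the ultraproduct of measurable sets $E_t$. Measurable sets are approximated from inside by internal ones. Fubini's theorem holds for the Loeb measure of a family of product spaces \cite{Ke}. We use these facts without further comment.

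Split the lower central series of $\rr$, and let $g^{(q)}$ be the component of $\log g$ in the $q$th layer. Endow
$$B(M,t)=\{g\in R:\ \|g^{(q)}\|\le e^{q(M+1)t}\text{ for all }q\}$$
with the normalized Haar measure, viewed as a probability measure on $R$. Right multiplication by an element $g$ with $\|\log g\|\le Ce^{Mt}$ changes the $q$th component by $O(e^{q(M+1)t-t})$. So this measure is asymptotically invariant under such elements as $t\to\infty$.

In the next statement, the definitions of Paragraph \ref{cone} are applied with a new scale $\sigma_m\to\infty$ in place of $t$, and with a nonprincipal ultrafilter on the integers $m$. We let $\Omega$ be the space of all sequences in $R$, with the Loeb measure defined by the $B(m,\sigma_m)$. Right multiplication by any moderate sequence preserves this measure.

\begin{prop}\label{tangent}
Let $G,G'\in\Ci$ be cone bilipschitz equivalent. There are an isomorphism $D:H\to H'$, a scale $(\sigma_m)$, an internal set $S\subset\Omega$ of measure one, and Borel maps $\Phi=(\Phi_m:R\to R')$ with the following property. If $n,n'\in S$ and $n^{-1}n'$ is moderate, then so is $\Phi(n)^{-1}\Phi(n')$, and
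\begin{equation}\label{depth}
C^{-1}|n^{-1}n'|_h\le|\Phi(n)^{-1}\Phi(n')|_{D(h)}\le C|n^{-1}n'|_h\qquad\forall h\in H.
\end{equation}
\end{prop}
\begin{proof}
Let $f:G\to G'$ be an equivalence. We can suppose it is Borel, by making it constant on the pieces of a countable Borel partition into uniformly bounded sets. Let $F:X\to X'$ be the induced bilipschitz map. For $x\in R(K)$, the map $\varphi_x(h)=\pi F[x,h]$ is Lipschitz from $H$ to $H'$, uniformly in $x$.

Choose $x$ at random in the ultraproduct of the $B(2,t)$. By Pansu's theorem \cite{Pan89}, each $\varphi_x$ is differentiable almost everywhere. So there is $h_0$, with $|\alpha(h_0)|\le1$ for all weights $\alpha$, at which almost every $\varphi_x$ is differentiable. Replace $f$ by the family $f_t(g)=f(\delta_t(h_0)g)$, and conjugate $x$ accordingly. Now $h_0=1$, and the law of $x$ is invariant under right multiplication by any $g$ with $|g|_1\le1$. Set
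$$\varphi_{x,g,\rho}(k)=\delta_{1/\rho}\big(\varphi_x(1)^{-1}\varphi_{xg}(\delta_\rho k)\big).$$
Differentiability means that $\varphi_{x,1,\rho}$ converges locally uniformly, as $\rho\to0$, to a homomorphism $D_x:H\to H'$ commuting with dilations.

By Lemma \ref{flat}, for $k$ in a fixed compact set, $F[x,\delta_\rho k]$ is within $o(\rho)$ of $[y,\varphi_x(1)\delta_\rho D_x(k)]$, where $y$ does not depend on $k$. Since $F$ is bilipschitz, (\ref{dist}) shows that $D_x$ is a bilipschitz embedding, with constants independent of $x$.

\begin{cla}\label{stable}
Fix $M$ and a compact set $Q\subset H$. As $\rho\to0$, the quantity $\sup_Qd(\varphi_{x,g,\rho},D_x)$ tends to zero in probability, uniformly over the elements $g$ with $|g|_1\le M\rho$.
\end{cla}

Indeed, suppose first that $\log g\in\rr_\alpha(K)$ with $\alpha\neq0$. The flats of $x$ and $xg$ agree on $\{\alpha\ge M\rho\}$, so $\varphi_{x,g,\rho}=\varphi_{x,1,\rho}$ on $\{\alpha\ge M\}$. Since $xg$ has the same law as $x$, with probability tending to one these two maps are uniformly close on compact sets to $h'D_{xg}$ and $D_x$ respectively, with $h'$ bounded. Such affine maps form a compact family, and two of them that agree on an open set are equal. This gives the claim for such $g$.

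In general, $\rr$ has a basis adapted to its lower central series and made of iterated brackets of vectors of nonzero weight. Kill the coordinates of $g$ successively by the corresponding group commutators. This writes $g$ as a product of boundedly many elements of the previous type, each of depth at most $CM\rho$ at $1$. Applying the first case to each factor proves the claim.

Now fix an integer $m$. Let $Q_m\subset H$ be a compact convex set containing the ball of radius $m$, and let $Q'_m$ be a finite $1/m$-net in it. All families $u$ in the ultraproduct of the $B(m,\rho t)$ satisfy $|u|_1\le M\rho$, with $M$ depending only on $m$. So for small $\rho$, Claim \ref{stable} and Fubini's theorem provide some $x$, and an internal set $E=(E_t)$ of such families with measure $>1-1/m$, such that
$$\sup_{Q_m}d(\varphi_{x,u,\rho},D_x)\le1/m\qquad\forall u\in E.$$
Put $\sigma=\rho t$ and $\tilde f_t(g)=\delta_t(\varphi_x(1))^{-1}f_t(x_tg)$. For $\omega$-almost every $t$, the following two statements hold.
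\begin{itemize}
\item For every $u\in E_t$ there is $y\in R'$ such that
$$d\big(\tilde f_t(u\,\delta_\sigma k),\ y\,\delta_\sigma D_x(k)\big)<C\sigma/m\qquad\forall k\in Q'_m.$$
Otherwise, a family of counterexamples $u_t$ would contradict Lemma \ref{flat}.
\item On $B(m,\sigma)\,\delta_\sigma(Q_m)$, the map $\tilde f_t$ is $C$-bilipschitz up to an additive error $\sigma/m$.
\end{itemize}
Pick such a $t$, with $\sigma\ge m$ and with $E_t$ of measure $>1-1/m$. Set $\sigma_m=\sigma$, $S_m=E_t$ and $D_m=D_x$. For $u\in S_m$, let $\Phi_m(u)$ be the first admissible $y$ in a fixed dense sequence of $R'$. Set $\Phi_m=1$ elsewhere.

Let $S$ be the ultraproduct of the $S_m$, and let $D$ be the ultralimit of the $D_m$. Compare the distance between $n_m\delta_{\sigma_m}k_m$ and $n'_m\delta_{\sigma_m}k_m$ with the distance between their images, where $k_m\in Q'_m$ tends to $h$. This gives (\ref{depth}).

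Finally, $D$ is an injective homomorphism. The same construction for an inverse of $f$ shows that $\dim H'\le\dim H$, so $D$ is an isomorphism.
\end{proof}

\section{Linearization of a tangent map}

We keep the data of Proposition \ref{tangent}, and $K$ refers to the scale $(\sigma_m)$. We identify $H'$ with $H$ through $D$, so the weights and rays of both groups lie in the same space. Set $N_i=\exp\nn_i$ and $M_i=\exp\mm_i$. Multiples of a given $\alpha\in i$ are ordered by their coefficients.

\begin{prop}\label{linear}
With this identification,
\begin{itemize}
\item[(i)] $\tr(i)\le\tr'(i)$ for every ray $i$;
\item[(ii)] there is an $H$-equivariant linear map $\ell:\rr^*+\mm\to\rr'$ which is injective on $\mm^*$ and satisfies Theorem \ref{general}\textnormal{(a)}.
\end{itemize}
\end{prop}

The proof will be completed at the end of this section.

\subsection{Frames}

Let $U\subset R'(K)$ be the group of elements of depth zero at every $h$. It consists of the $\exp y$ with $y\in\rr'_0(K)$ and $v(y)\le0$.

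Suppose that $g\in R'(K)$ has depth zero on a half-space $\{\alpha\ge a\}$, where $\alpha\in i$. A weight outside $i\cup\{0\}$ is unbounded below on this half-space, so the corresponding component of $\log g$ vanishes. Hence $g\in N'_i(K)U$. Its factor in $N'_i(K)$ is unique, and equals $g\exp(-g_0)$.

By (\ref{depth}), this applies to $g=\Phi(n)^{-1}\Phi(nx)$ when $x\in N_i(K)$ and $n,nx\in S$. We denote the factor by $c_n(x)\in N'_i(K)$. For each $x$, it is defined for almost every $n$, and does not depend on the sequence representing $x$.

Fix a real basis of $\rr$ made of weight vectors and containing a basis of $\mm$. Let $K_0\subset K$ be any countable subfield containing the structure constants and an element with $v>0$. Choose a representing sequence for each element of the countable group $R(K_0)$. For almost every $n$, we have $ng\in S$ for all $g\in R(K_0)$. Fix such an $n$, and put $\Psi(g)=\Phi(n)^{-1}\Phi(ng)\in R'(K)$.

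A {\it frame} is a pair $s=(g,g')$ with $g\in R(K_0)$ and $g'\in\Psi(g)U$. A {\it letter} is an element $x\in N_i(K_0)$, for some ray $i$. Two letters are {\it independent} if their rays span a plane. By the above, there is a unique $c(s,x)\in N'_i(K)$ such that
$$s\cdot x=(gx,\ g'c(s,x))$$
is a frame. For $s_0=(1,1)$ we have $c(s_0,x)=c_n(x)$.

Call {\it sector} a ray, or the convex hull of two independent rays. For a sector $\Sigma$, let $N_\Sigma$ be the subgroup whose weights lie in $\Sigma$. Each element of $N_\Sigma(K_0)$ is a product of letters, one for each occupied ray of $\Sigma$. Let $\hat R$ be the group generated by the letters, subject to the relations that hold in the groups $N_\Sigma(K_0)$. It has a natural homomorphism $g\mapsto\bar g$ to $R(K_0)$.

Since $N'_\Sigma(K)\cap U=\{1\}$, each defining relation acts trivially on frames. So $\hat R$ acts on frames, and $c$ extends to a cocycle:
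$$s\cdot g=s\,(\bar g,c(s,g)),\qquad c(s,gg')=c(s,g)\,c(s\cdot g,g').$$
From now on we only consider frames in the orbit of $s_0$.

\subsection{A homomorphism}

If $x,y$ are independent letters, then in $\hat R$ we have
\begin{equation}\label{comm}
xy=yx\,z_1\cdots z_p,
\end{equation}
where each $z_q$ lies in $M_k(K_0)$ for a ray $k$ interior to the sector of $x$ and $y$, and these rays are distinct.

\begin{lem}\label{indep}
If $x,y$ are independent letters, then $c(s\cdot y,x)=c(s,x)$.
\end{lem}
\begin{proof}
Let $i,j$ be their rays, and let $\Sigma$ be the sector they span. Apply the cocycle to (\ref{comm}). Project the result to the quotient of $N'_\Sigma$ by the subgroup whose weights are interior to $\Sigma$. This quotient is $N'_i\times N'_j$, and the first components give the lemma.
\end{proof}

For a line $L$ in $\Hom(H,\R)$, let $J_L\subset\hat R$ be the subgroup generated by the letters whose ray is not contained in $L$. By (\ref{comm}), it is normal. By Lemma \ref{indep},
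\begin{equation}\label{inv}
c(s\cdot g,x)=c(s,x)\quad\text{if the ray of $x$ is in $L$ and $g\in J_L$.}
\end{equation}
Let $J$ be the intersection of all the $J_L$.

\begin{lem}\label{theta}
For $g\in J$, the element $\theta(g)=c(s,g)$ does not depend on $s$. The map $\theta:J\to R'(K)$ is a homomorphism, and for every letter $x$,
$$\theta(xgx^{-1})=c_n(x)\,\theta(g)\,c_n(x)^{-1}.$$
Moreover $J$ contains all the groups $M_i(K_0)$.
\end{lem}
\begin{proof}
Let $w$ be a letter, with ray in a line $L$. Since $g\in J_L$, we can write $g=y_1\cdots y_p$, where the ray of $y_q$ lies in a line $L_q\neq L$. Put $g_q=y_1\cdots y_{q-1}$. Then $w$, and hence $g_q^{-1}wg_q$, belongs to $J_{L_q}$. By (\ref{inv}),
$$c(s\cdot wg_q,y_q)=c(s\cdot g_q,y_q).$$
Multiplying over $q$ gives $c(s\cdot w,g)=c(s,g)$. So $\theta$ is well defined, and it is a homomorphism by the cocycle identity. The conjugation formula follows from
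$$c(s_0\cdot xg,x^{-1})=c(s_0\cdot x,x^{-1})=c_n(x)^{-1}.$$

It remains to show that $M_i(K_0)\subset J_L$ when $i\subset L$. We argue by descending induction on the weights $\gamma\in i$. By Lemma \ref{ideal}, $\mm_\gamma$ is spanned by brackets $[e,e']$ of independent basis vectors. Take $x=\exp(\lambda e)$ and $y=\exp e'$ in (\ref{comm}), with $\lambda\in K_0$. The letters $x$ and $y$ lie in $J_L$, and so do the factors $z_q$ with ray different from $i$. Hence so does the factor with ray $i$. Its logarithm is $\lambda[e,e']$ plus terms of $\mm_i$ of higher weight. This completes the induction.
\end{proof}

In particular $c_n$ is a homomorphism on $M_i(K_0)$. The field $K_0$ was arbitrary. So for any given $x,x'\in M_i(K)$, we have $c_n(xx')=c_n(x)c_n(x')$ for almost every $n$.

\begin{lem}\label{homog}
Let $z\in\mm_i(K)$ and $\lambda\in K$. For almost every $n$,
$$\log c_n(\exp\lambda z)=\lambda\log c_n(\exp z).$$
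\end{lem}
\begin{proof}
Put $\psi(\mu)=\log c_n(\exp\mu z)$. For fixed $\mu,\mu'$ and almost every $n$, the elements $c_n(\exp\mu z)$ and $c_n(\exp\mu'z)$ commute, and
\begin{equation}\label{add}
\psi(\mu+\mu')=\psi(\mu)+\psi(\mu').
\end{equation}
So we may assume $\lambda>0$. Replacing $(z,\lambda)$ by $(\lambda z,1/\lambda)$ if necessary, we may assume $\lambda\le1$.

Below, intervals denote their ultrapowers, with the Loeb measure. The function $\psi$ is given by a sequence of Borel functions $\psi_m$. By Fubini's theorem, for almost every $n$, equation (\ref{add}) holds for almost every $(\mu,\mu')\in[0,3]^2$. Fix such an $n$. For {\it every} $\nu\in[0,1]$ and almost every $\mu,\mu'\in[0,2]$, we have
$$\psi(\nu+\mu)+\psi(\mu')=\psi(\nu+\mu+\mu')=\psi(\mu)+\psi(\nu+\mu').$$
So $\psi(\nu+\mu)-\psi(\mu)$ is almost surely equal to a constant $\chi(\nu)\in\nn'_i(K)$. This constant is represented by the sequence $\chi_m(\nu_m)$ of coordinatewise medians of $\mu\mapsto\psi_m(\nu_m+\mu)-\psi_m(\mu)$.

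It follows that $\chi(\nu+\nu')=\chi(\nu)+\chi(\nu')$ for all $\nu,\nu'\ge0$ with $\nu+\nu'\le1$. As this concerns all sequences $\nu,\nu'$, the function $\chi_m$ is bounded for almost all $m$ in the sense of the ultrafilter, and
$$\eps_m=\sup_{\nu,\nu'}\|\chi_m(\nu+\nu')-\chi_m(\nu)-\chi_m(\nu')\|$$
is negligible. Let $\eta(\nu)=\chi_m(\nu)-\nu\chi_m(1)$ and $a=\sup\|\eta\|$. Doubling shows that $\|\eta\|\le(a+\eps_m)/2$ on $[0,1/2]$. Comparing $\nu$ with $1-\nu$ shows that $\|\eta\|\le(a+3\eps_m)/2$ on $[1/2,1]$. Hence $a\le3\eps_m$, and $\chi(\nu)=\nu\chi(1)$.

Finally, for almost every $n$, equation (\ref{add}) holds for the pairs $(\lambda,\mu)$ and $(1,\mu)$, for almost every $\mu$. So $\psi(\lambda)=\chi(\lambda)$ and $\psi(1)=\chi(1)$.
\end{proof}

\subsection{The linear map}

We freely use the Malcev correspondence between uniquely divisible nilpotent groups and nilpotent rational Lie algebras. For a basis vector $e\in\rr^*$, set $a(e)=\log c_n(\exp e)$. If $e\in\nn_i$, then $a(e)\in\nn'_i(K)$.

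\begin{lem}\label{graph}
For almost every $n$, there is a weight-preserving, $K_0$-linear Lie homomorphism $\Lambda:\mm(K_0)\to\rr'(K)$ such that $c_n(\exp z)=\exp\Lambda z$ for $z\in\mm_i(K_0)$, and
\begin{align}
[a(e),\Lambda z]&=\Lambda[e,z]&&\text{for }z\in\mm(K_0),\label{r1}\\
[a(e),a(e')]&=\Lambda[e,e']&&\text{for independent basis vectors }e,e'.\label{r2}
\end{align}
\end{lem}
\begin{proof}
Consider the subgroup $\Gamma=\{(\bar g,\theta(g)):g\in J\}$ of $R(K_0)\times R'(K)$. Its elements are frames, so by (\ref{depth}) and (\ref{ultra}),
\begin{equation}\label{gam}
|g'|_h\le C|g|_h\qquad\forall (g,g')\in\Gamma,\ h\in H.
\end{equation}
By Lemma \ref{theta}, $\Gamma$ is normalized by the elements $p_e=\exp(e,a(e))$. By Lemma \ref{homog}, for almost every $n$ it contains $\exp\lambda(z,a(z))$, for all $\lambda\in K_0$ and all basis vectors $z\in\mm^*$.

Let $\g$ be the $K_0$-subalgebra generated by the images of these vectors $(z,a(z))$ under the group generated by the $p_e$. Then $\exp\g\subset\Gamma$, and $\g$ is stable under each $\ad(e,a(e))$. As $\rr^*$ generates $\rr$, the first projection of $\g$ is $\mm(K_0)$.

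If $(0,y)\in\g$, then (\ref{gam}) shows that $\exp\lambda y\in U$ for all $\lambda\in K_0$. Since $v$ is unbounded on $K_0$, this forces $y=0$. So $\g$ is the graph of a Lie homomorphism $\Lambda$, which satisfies (\ref{r1}). The group $M_i(K_0)$ is generated by the one-parameter subgroups of its basis vectors, so $c_n=\exp\circ\Lambda\circ\log$ on it.

If $e,e'$ are independent, then Lemma \ref{indep} and (\ref{comm}) show that the commutator of $p_e$ and $p_{e'}$ is a product of elements $(z_q,\theta(z_q))$. So it lies in $\exp\g$. Thus $(e,a(e))$ and $(e',a(e'))$ commute modulo $\g$, which is (\ref{r2}).

Let $z\in\mm_\alpha$ be a basis vector, and apply (\ref{gam}) to $\exp\lambda(z,\Lambda z)$. If $\alpha=0$, the right-hand side does not depend on $h$, so $\Lambda z$ has weight zero. If $\alpha\neq0$, then for every weight $\beta$ we get
$$v(\lambda)+v((\Lambda z)_\beta)\le\beta(h)\quad\text{whenever }\alpha(h)=v(\lambda).$$
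Letting $h$ and $\lambda$ vary, we obtain $(\Lambda z)_\beta=0$ for $\beta\neq\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]~

(ii) Define a $K$-linear map $\ell_n$ on basis vectors as follows. For $z\in\mm$, let $\ell_nz=\Lambda z$. For $e\in\rr_\alpha$ with $\alpha\neq0$, let $\ell_ne$ be the component of $a(e)$ of weight $\alpha$. The two definitions agree on $\mm^*$, where $\ell_n$ does not depend on $K_0$.

Take weight components in (\ref{r1}) and (\ref{r2}). In (\ref{r2}), with $e,e'$ of weights $\alpha,\beta$, the vectors $a(e)$ and $a(e')$ are supported on independent rays. So the component of weight $\alpha+\beta$ of the left-hand side is $[\ell_ne,\ell_ne']$. We conclude that $\ell_n$ satisfies Theorem \ref{general}(a).

We check that $\ell_n$ is injective on $\mm_i(K)$ for almost every $n$. For each $x\in M_i(K)$, enlarging $K_0$ shows that, for almost every $n$,
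\begin{equation}\label{good}
nx\in S\quad\text{and}\quad c_n(x)=\exp(\ell_n\log x).
\end{equation}
Choose $x$ at random in the ultrapower of a ball of $M_i$, with the Haar measure. For almost every $n$, (\ref{good}) holds for almost every $x$. Suppose that $\ell_nz=0$ with $z\neq0$, and rescale $z$ so that $v(z)<0$. Right multiplication by $\exp z$ preserves the law of $x$, so (\ref{good}) holds for some $x$ and for $x'=x\exp z$. Since $\ell_n$ is a Lie homomorphism on $\mm_i(K)$, we have $c_n(x)=c_n(x')$. Hence $\Phi(nx)^{-1}\Phi(nx')\in U$. But $\exp z$ has positive depth at some $h$, which contradicts (\ref{depth}).

So the required map exists over $K$. Its existence is expressed by finitely many polynomial equations and inequations with real coefficients. As $K$ is an ordered extension of $\R$, Tarski's principle gives a solution over $\R$.

(i) We may assume that $N_i\neq\{1\}$. Choose $h$ on which the elements of $i$ are positive, and put $\tau=\tr(i)(h)$ and $\tau'=\tr'(i)(h)$. Fix compact symmetric neighborhoods $V,V'$ of $1$ in $N_i,N'_i$. Let $V_r,V'_r$ be their conjugates by $\delta_{r\sigma_m}(h)$. Conjugation multiplies their volumes by $e^{r\sigma_m\tau}$ and $e^{r\sigma_m\tau'}$.

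Fix $0<\eps<1$. Let $Z_m$ be a maximal subset of $V_1$ such that $x^{-1}x'\notin V_\eps$ for distinct $x,x'$. It has at least $e^{(1-\eps)\sigma_m\tau}$ elements. By averaging, there is $n\in S$ such that $n_mx\in S_m$ for at least half of the $x\in Z_m$.

Consider families $x,x'$ of such elements, with $x_m\neq x'_m$. By (\ref{depth}), $c_n(x)$ has depth zero at $h$, while $c_n(x)^{-1}c_n(x')$ has positive depth at $1$. This holds for all such families. So for almost all $m$ in the sense of the ultrafilter, the corresponding translates of $V'$ are pairwise disjoint and contained in $V'_{1+\eps}$. Comparing volumes gives $(1-\eps)\tau\le(1+\eps)\tau'$, and we let $\eps\to0$.
\end{proof}

\section{Cone equivalences between models}

\begin{proof}[Proof of Theorem \ref{general}]
Propositions \ref{tangent} and \ref{linear} provide $D:H\to H'$ and $\ell$, satisfying (a). They also apply with $G$ and $G'$ exchanged, and then provide $D':H'\to H$ and $\ell'$. So each inequality of dimensions obtained below also holds in the reverse direction.

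(b) By (a) and Lemma \ref{ideal}, $\ell$ maps $\mm^*$ into $\mm'^*$. It is injective there, so $\dim\mm^*\le\dim\mm'^*$. By symmetry, $\ell(\mm^*)=\mm'^*$.

If $x\in\rr^*$ is a weight vector outside $\cc$, then $[x,y]\neq0$ for some $y$ independent of $x$. So $[\ell x,\ell y]=\ell[x,y]\neq0$, and $\ell x\notin\cc'$. Thus the preimage $\mathfrak{p}$ of $\cc'$ in $\rr^*$ is contained in $\cc$, and
$$\dim\rr^*/\cc\le\dim\rr^*/\mathfrak{p}\le\dim\rr'^*/\cc'.$$
By symmetry these are equalities. So $\mathfrak{p}=\cc$, and $\ell$ induces an isomorphism $\rr^*/\cc\to\rr'^*/\cc'$.

In particular $\rr'^*=\ell(\rr^*)+\cc'$. By Lemma \ref{ideal} and (a),
$$\mm'_0=\sum_{\alpha\neq0}[\ell(\rr_{-\alpha}),\ell(\mm_\alpha)]=\ell(\mm_0).$$
So $\ell(\mm)=\mm'$, and by symmetry $\ell$ is bijective on $\mm$.

(c) Here we do not identify $H$ with $H'$, and we write $D^*,D'^*$ for the transposed maps. Put $T=D^*D'^*$. Proposition \ref{linear}(i), applied twice, gives for every ray $i$
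\begin{equation}\label{chain}
\tr(Ti)\le D^*\tr'(D'^*i)\le T\tr(i).
\end{equation}
So $T^{-1}$ maps the finite set of occupied rays into itself, and therefore permutes it. By (b), $T$ also permutes the weights of $\mm$. Since $G$ is linked, some power $T^p$ with $p\ge1$ is the identity on the span of the weights.

For an occupied ray $i$, iterating (\ref{chain}) $p$ times leads from $\tr(i)$ to $\tr(i)$. So all the inequalities are equalities. For any other ray, all terms of (\ref{chain}) vanish. Hence $\tr(D^*j)=D^*\tr'(j)$ for every ray $j$ of $G'$.
\end{proof}

\begin{lem}\label{finish}
Suppose that $\ell$ satisfies \textnormal{(a)} and \textnormal{(b)} of Theorem \ref{general} and maps $\rr^*$ bijectively onto $\rr'^*$. If $G$ satisfies \textnormal{(N2)}, then $G$ and $G'$ are isomorphic.
\end{lem}
\begin{proof}
By (N2), zero is not a weight of $\rr/\mm$. So $\ell$ is defined on all of $\rr$. It is injective, and $\ell(\cc)=\cc'$.

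Let $x\in\rr_\alpha$ and $y\in\rr_\beta$ be weight vectors outside $\mm$, with $\alpha,\beta$ linearly dependent. The vector $u=[\ell x,\ell y]-\ell[x,y]$ has weight $\alpha+\beta$, which is nonzero by (N2). If $w$ is a weight vector independent of $x$, then (a) and the Jacobi identity give
$$[u,\ell w]=\ell\big([x,[y,w]]-[y,[x,w]]-[[x,y],w]\big)=0.$$
Since $\ell(\rr^*)=\rr'^*$, we get $u\in\cc'=\ell(\cc)$. But $\alpha+\beta$ is not a weight of $\cc$, so $u=0$.

Together with (a), this shows that $\ell$ is a Lie homomorphism. Its image contains $\rr'^*$, which generates $\rr'$. So $\ell$ is an $H$-equivariant isomorphism $\rr\to\rr'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{general} to $G_\infty$ and any other model of $G$. By (b), the kernel of $\ell$ on $\rr^*$ lies in $\cc$. By (N1) it lies in $\mm$, so it is zero. By Lemma \ref{ndlinked}, $G_\infty$ is linked, so $\tr(i)=\tr'(i)$ for all rays $i$. An injective weight-preserving map $\nn_i\to\nn'_i$ between spaces with the same trace is surjective. Hence Lemma \ref{finish} applies, and the two models are isomorphic. The last assertion follows because every connected Lie group has a model \cite{Cor11}.
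\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
By Theorem \ref{general}(c), the two groups have the same nonzero weights, each of multiplicity one. By (b), $\ell$ is bijective on $\rr_\alpha$ unless this line lies in $\cc$ and not in $\mm$. In that case $\rr'_\alpha$ lies in $\cc'$ and not in $\mm'$, and we redefine $\ell$ on $\rr_\alpha$ to be any isomorphism onto $\rr'_\alpha$. By Lemma \ref{ideal} and the definition of $\cc$, properties (a) and (b) persist.

Each ray contains at most one weight, so a nonzero sum of two linearly dependent nonzero weights is never a weight. Thus (N2) holds, and Lemma \ref{finish} applies.
\end{proof}

\end{document}
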